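\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\M}{{\mathbb M}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\X}{{\mathbb X}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Ver}{\mathrm{Ver}}
\newcommand{\sep}{\mathrm{sep}}

\begin{document}

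\title[Relative Bogomolov conjecture]{Relative Bogomolov conjecture for products of ordinary abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In positive characteristic, we prove the relative Bogomolov conjecture and the analogue of Gao's formula for the Betti rank, for subvarieties of any dimension in fibered products of elliptic curves and ordinary abelian surfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the relative Bogomolov conjecture over function fields of characteristic $p>0$, and establish it for subvarieties of every dimension in fibered products of elliptic curves, ordinary abelian surfaces and constant abelian varieties. It is deduced from an analogue of Gao's formula for the generic rank of the Betti map, which we prove for the same abelian schemes. The main outside inputs are theorems of de Jong and D'Addezio on $p$-divisible groups and $F$-isocrystals.

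We do not settle the conjecture for all abelian schemes. Non-constant simple factors of dimension at least $3$, and non-constant simple surfaces of $p$-rank $1$, are not covered.

\subsection{Sections and heights}\label{sec def}

Fix an algebraically closed field $k$ of characteristic $p>0$ and a finitely generated extension $F/k$ of transcendence degree $d$. Consider an abelian variety $A$ of dimension $g$ over $F$ and a point $P\in A(F)$. We say that $P$ \emph{generates} $A$ if $\Z P$ is Zariski dense in $A$.

\subsubsection{Models}
A \emph{model} of $(A,P)$ consists of:
\begin{itemize}
\item a closed subvariety $U$ of an affine space over $k$, with function field $F$;
\item an abelian scheme $\sA\subset\P^e_U$ extending $A$, such that $\sO_\sA(1)$ is symmetric and trivial along the zero section, and $P$ extends to a section.
\end{itemize}
A \emph{curve in $U$} is a smooth projective curve $C$ over $k$ together with a point of $U(k(C))$. For a morphism $\phi$ from $U$ to a projective space, let $H_\phi(C)$ be the degree of the pull-back of $\sO(1)$ to $C$. We write $M$ for this function when $\phi$ is the given embedding of $U$, and $H_Q$ when $\phi:U\to\P^e$ comes from a section $Q$ of $\sA$. The canonical height of $Q$ over $k(C)$ is
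$$\sL_Q(C)=\lim_{n\to\infty}n^{-2}H_{nQ}(C).$$

\subsubsection{The rank of a section}
Each $H_\phi$ comes from a globally generated line bundle on a compactification of $U$, so these functions have intersection numbers. Set
$$\sL_P^j\cdot M^{d-j}=\lim_{n\to\infty}n^{-2j}\,H_{nP}^j\cdot M^{d-j}.$$
The \textbf{rank} $\nu(P)$ is the largest $j\le d$ for which this number is positive. We recall in \S\ref{sec int} why the limit exists and why $\nu(P)$ is independent of the model. The rank plays the role of half the generic rank of the complex Betti map. The equality $\nu(P)=d$ is non-degeneracy in the sense of Yuan--Zhang \cite[\S6.2]{YZ}.

\subsubsection{Fields of definition}
Let $k'$ be an algebraically closed field between $k$ and $\overline F$. The pair $(A,P)$ \emph{descends to $k'$} if there are an abelian variety $A'$ over $k'$ and an isogeny $A_{\overline F}\to A'_{\overline F}$ sending $P$ into $A'(k')$. The \textbf{expected rank} of $P$ is
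\begin{equation}\label{eq gamma}
\gamma(P)=\min\big(\dim B+\trdeg(k'/k)\big).
\end{equation}
The minimum runs over abelian subvarieties $B\subset A_{\overline F}$ and fields $k'$ such that $(A/B,P)$ descends to $k'$. Here and below, $P$ also denotes its image in a quotient.

We say that $A$ has \textbf{small factors} if each simple factor of $A_{\overline F}$ is an elliptic curve, or an ordinary abelian surface, or isogenous to an abelian variety defined over $k$. The number of factors is arbitrary, and they may be isogenous to one another.

\subsection{Relative Bogomolov conjecture}

Let $K$ be the function field of a curve over $k$. Let $\sA\to S$ be an abelian scheme of relative dimension $g$ over a variety over $\overline K$. Denote by $\hat h$ the fiberwise canonical height on $\sA(\overline K)$ attached to a symmetric and relatively ample line bundle.

A subvariety $X\subset\sA$ dominating $S$ determines a pair $(A,P)$: the pull-back of $\sA$ to the generic point of $X$, with its tautological point. This pair is defined over a finitely generated field $F\supset K$ with $\trdeg(F/k)=\dim X+1$. A \emph{constant quotient} of $X$ is a nonzero quotient $A/B$ such that $(A/B,P)$ descends to a field $k'$ not containing $K$. Such quotients have to be taken into account over function fields. For instance, if $\sA$ and $X$ are defined over $k$, then $X(k)$ is a dense set of points of height $0$.

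\begin{thm}[relative Bogomolov conjecture for small factors]\label{thm bog}
Suppose that $A$ has small factors, that $P$ generates $A$, and that $X$ has no constant quotient. If $\dim X<g$, then for some $\epsilon>0$ the set
$$\{x\in X(\overline K):\ \hat h(x)<\epsilon\}$$
is not Zariski dense in $X$.
\end{thm}

The point $P$ generates $A$ under the usual hypothesis that $\bigcup_n[n]X$ is dense in $\sA$. The theorem is a consequence of the following formula, stated in the setting of \S\ref{sec def}.

\begin{thm}[rank formula]\label{thm rank}
If $A$ has small factors and $P$ generates $A$, then $\nu(P)=\gamma(P)$.
\end{thm}

We now review earlier work. Over $\overline\Q$, the relative Bogomolov conjecture was formulated by Dimitrov--Gao--Habegger \cite[Conjecture 1.2]{DGH22}, after a conjecture of Zhang \cite{Zha} on sections over curves. Its consequence for torsion points, the relative Manin--Mumford conjecture, is a theorem of Gao--Habegger \cite{GH}. For small points, DeMarco--Mavraki \cite{DM} treated sections of products of elliptic surfaces over a curve, and K\"uhne \cite{Kuh} treated all subvarieties of fibered products of elliptic curves. K\"uhne's theorem is the closest precedent of Theorem \ref{thm bog}. These two works rely on equidistribution at an archimedean place.

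Over the complex numbers, the rank formula holds for all abelian schemes. This was proved by Gao \cite{Gao} with the mixed Ax--Schanuel theorem, following work of Andr\'e--Corvaja--Zannier \cite{ACZ}.

In positive characteristic, Xie--Yuan \cite{XY} proved the Bogomolov conjecture for subvarieties of a single abelian variety, building on work of Gubler and Yamaki. Uniform versions were obtained by Yuan \cite{Yua} for curves in their Jacobians and by Lin--Lu--Yap \cite{LLY} in general. These results concern subvarieties of positive dimension in one fiber, so they give no information when $X$ is a section. We are not aware of an earlier proof of Theorem \ref{thm bog} or Theorem \ref{thm rank}.

\subsection{Plan of proof}

The inequality $\nu(P)\le\gamma(P)$ is elementary, and is proved in \S\ref{sec int}. For the opposite inequality, we specialize to $\overline\F_p$, where every value of $P$ is torsion. The argument then has two independent parts.

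In \S\ref{sec isolated}, we show that a section with an isolated zero is non-degenerate. Consider first a section of an abelian surface over a base of dimension $2$. If $q$ is a power of $p$, then the zero of $qP$ has multiplicity at least $q^2$. If $P$ is degenerate, then the relevant intersection number is $O(q^2)$. The two estimates have the same order, so they are compatible. An auxiliary function vanishing to high order along the zero section improves the comparison by an arbitrarily large constant, and this gives a contradiction.

For a product, we pass to a component of the zero locus in one factor and use induction. This component has codimension at most $2$, which is the only reason for the bound on the dimensions of the factors. Passing to components of torsion loci, and bounding them by a total intersection number when the intersection is not proper, are techniques used by Xie--Yuan \cite[\S2, \S5]{XY}.

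In \S\ref{sec ax}, we find a point at which the torsion locus has codimension at least $\gamma(P)$. This part applies to all ordinary abelian varieties. Descent along powers of $p$ attaches $g$ elements of $\varprojlim (F^\sep)^\times/p^n$ to $P$, and they serve as Betti coordinates. A differential argument modeled on that of Ax \cite{Ax} reduces their independence to linear independence over $\Z_p$. The latter follows from the theorems of de Jong and D'Addezio.

The two parts are combined in \S\ref{sec final}.

\subsection{Notation and Terminology}
\begin{itemize}
\item Varieties are integral, and subvarieties are closed.
\item The symbols $\overline F$ and $F^\sep$ stand for algebraic and separable closures.
\item For an abelian scheme $\sA$ in characteristic $p$, we factor $[p^n]$ as the relative Frobenius $\Fr^n:\sA\to\sA^{(p^n)}$ followed by the Verschiebung $\Ver^n$. The scheme $\sA$ is \emph{ordinary} if $\Ver$ is \'etale.
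\item The ideal generated by the $q$-th powers of the elements of an ideal $\fm$ is written $\fm^{[q]}$.
\item Tensor products of line bundles are written as sums.
\end{itemize}

\section{Intersection numbers of heights}\label{sec int}

This section collects the facts about $\nu(P)$ which hold for every abelian variety. They are standard, and can also be expressed with the adelic line bundles of \cite{YZ}. We fix a model $(U,\sA)$.

\subsection{Comparison of heights}

\begin{lem}\label{lem compare}
Let $\phi,\psi$ be morphisms from $\sA$ to projective spaces with $\phi^*\sO(1)\simeq\psi^*\sO(1)$. There is a constant $c$ such that
$$|H_{\phi\circ Q}(C)-H_{\psi\circ Q}(C)|\le c\,M(C)$$
for all sections $Q$ and all curves $C$ in $U$.
\end{lem}

\begin{proof}
Take a compactification of $\sA$ over the projective closure of $U$ to which $\phi$ and $\psi$ extend. Then $\sA$ is the complement of the preimage of the hyperplane at infinity. For large $c$, the given isomorphism and its inverse therefore extend to sections of $\pm(\phi^*\sO(1)-\psi^*\sO(1))+cM$. These sections have no zero on $\sA$, so both bundles have non-negative degree on curves meeting $\sA$.
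\end{proof}

Apply the lemma to $[2]^*\sO(1)\simeq\sO(4)$ and sum a geometric series. This gives the estimate of Silverman and Tate \cite{Sil}:
\begin{equation}\label{eq tate}
|H_{nQ}-n^2\sL_Q|\le cM,
\end{equation}
where $c$ is independent of $Q$ and $n$.

\subsection{Intersection numbers}

For functions $N,N'$ on curves, write $N\le N'$ if the inequality holds for all curves in some dense open subset of $U$. Every $H_\phi$ is bounded by a multiple of $M$ in this sense.

General hyperplanes represent a product $H_{\phi_2}\cdots H_{\phi_d}$ by an effective $1$-cycle whose components all meet a prescribed dense open set. Hence intersection with such a product preserves inequalities between linear combinations of the $H_\phi$. By \eqref{eq tate}, we can then define intersection numbers involving the functions $\sL_Q$, by replacing $\sL_Q$ with $n^{-2}H_{nQ}$ and passing to the limit. These numbers are non-negative, symmetric, multilinear and monotone for $\le$. We write $N_1\cdots N_{\dim Z}\cdot Z$ for the intersection number of the restrictions to a subvariety $Z\subset U$.

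Two choices of $M$ bound each other up to constants. The same holds for the canonical heights of two polarizations, or of isogenous pairs. A generically finite base change multiplies intersection numbers by its degree. Thus $\nu(P)$ is independent of the model. It is also unchanged by finite extensions of $F$, by isogenies, and by passing to a nonzero multiple of $P$. These operations preserve $\gamma(P)$ as well.

We need the following form of B\'ezout's inequality, in which excess components are allowed. Compare \cite[Proposition 2.4]{XY}.

\begin{lem}\label{lem bezout}
Let $s_1,\dots,s_r$ be sections of globally generated line bundles $H_1,\dots,H_r$ on a projective compactification of $U$. Let $Z$ run over the irreducible components of codimension $r$ of their common zero locus in $U$, and let $e_Z$ be the multiplicity of $(s_1,\dots,s_r)$ in $\sO_{U,Z}$. If each $N_j$ is of the form $H_\phi$ or $\sL_Q$, then
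$$\sum_Z e_Z\,(N_1\cdots N_{d-r}\cdot Z)\le H_1\cdots H_r\cdot N_1\cdots N_{d-r}.$$
If $s_i\in\fm_Z^{a_i}$ for all $i$, then $e_Z\ge a_1\cdots a_r$.
\end{lem}

\begin{proof}
By passing to the limit, we may assume that the $N_j$ are nef line bundles on the compactification. Each distinguished variety of the intersection contributes a non-negative cycle by \cite[Theorem 12.2]{Ful}, and a proper component $Z$ contributes $e_Z[Z]$. The last assertion is \cite[Theorem 14.9]{Mat}.
\end{proof}

\subsection{Two consequences}

The first one is the height inequality of \cite{DGH21,YZ} in our setting.

\begin{lem}\label{lem big}
If $\nu(P)=d$, then $\epsilon M\le\sL_P$ for some $\epsilon>0$.
\end{lem}

\begin{proof}
Take $c>0$ as in \eqref{eq tate}. For large $n$ we have $H_{nP}^d>2cd\,H_{nP}^{d-1}\cdot M$. By Siu's criterion \cite[Theorem 2.2.15]{Laz}, the class $H_{nP}-2cM$ is big. Hence $2cM\le H_{nP}\le n^2\sL_P+cM$.
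\end{proof}

\begin{lem}\label{lem upper}
We have $\nu(P)\le\gamma(P)$.
\end{lem}

\begin{proof}
Take $B$ and $k'$ as in \eqref{eq gamma}, and put $b=\dim B$ and $m=\trdeg(k'/k)$. After an isogeny and a finite extension, we have $A=B\times A'$ and $P=(Q,P')$, where $(A',P')$ is pulled back from a variety of dimension $m$. For the product polarization, $\sL_P=\sL_Q+\sL_{P'}$. Every intersection number with $m+1$ factors $\sL_{P'}$ vanishes.

After shrinking $U$, a linear projection gives a morphism $\phi$ from the model of $B$ to $\P^b$. By Lemma \ref{lem compare}, $\sL_Q$ differs from $n^{-2}H_{\phi\circ nQ}$ by at most $O(n^{-2})M$. So every intersection number with $b+1$ factors $\sL_Q$ vanishes too. Expanding the powers of $\sL_P$ gives $\nu(P)\le b+m$.
\end{proof}

\section{Isolated zeros}\label{sec isolated}

In this section we prove the following criterion for non-degeneracy.

\begin{pro}\label{pro isolated}
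Let $(U,\sA)$ be a model such that $\sA$ is a fibered product of ordinary abelian schemes of relative dimension at most $2$. If the zero locus of the section $P$ has an isolated point, then $\sL_P^d>0$.
\end{pro}

\subsection{Reduction to codimension two}

We use induction on $d$, the case $d=0$ being trivial. We may replace $U$ by its normalization and use a product polarization. Write $\sL=\sL_P$, and assume for contradiction that
\begin{equation}\label{eq degenerate}
\sL^d=0.
\end{equation}

Let $s$ be the isolated zero. There is a factor $\sB$ of $\sA$ in which the component $Q$ of $P$ is not identically zero. Let $Z$ be an irreducible component through $s$ of the zero locus of $Q$. Its codimension is at least $1$ and at most the relative dimension $b\le 2$ of $\sB$. The induction hypothesis applies to $P|_Z$, so
$$w:=\sL^{\dim Z}\cdot Z>0.$$

The point $s$ is no longer needed, and we shrink $U$ around the generic point of $Z$. We can then choose homogeneous coordinates $x_0,\dots,x_e$ on $\sB$ such that the zero section is $(1:0:\dots:0)$ and the first $b$ of the functions $u_j=x_j/x_0$ are local parameters along it. Since $\sL_Q\le\sL$, there is an integer $c\ge1$ with
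\begin{equation}\label{eq bounds}
H_{nQ}\le n^2\sL+cM,\qquad H_{nP}\le n^2\sL+cM\qquad(n\ge1).
\end{equation}

Let $\fm$ be the maximal ideal of $\sO_{U,Z}$. For a power $q$ of $p$, let $J_q\subset\sO_{U,Z}$ be the ideal generated by $u_1(qQ),\dots,u_b(qQ)$. Then
\begin{equation}\label{eq Jq}
J_q\subset\fm^q,\qquad J_q\text{ is $\fm$-primary}.
\end{equation}
The inclusion holds because $[q]$ factors through Frobenius. As $\sB$ is ordinary, the zero section is open in the underlying space of $\sB[q]$. So $Q$ and $qQ$ have the same zero set near the generic point of $Z$, which gives the second assertion.

Suppose that $Z$ has codimension $1$. Some $x_j(qQ)$ with $j\ge1$ is a nonzero section of $H_{qQ}$ vanishing to order at least $q$ along $Z$. Lemma \ref{lem bezout} gives
$$qw\le H_{qQ}\cdot\sL^{d-1}\le c\,M\cdot\sL^{d-1}$$
for all $q$, which is absurd.

So $Z$ has codimension $2$, and $b=2$. Put $\mu=\sL^{d-1}\cdot M$. Applying Lemma \ref{lem bezout} to $x_1(qQ)$ and $x_2(qQ)$, we obtain
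$$q^2w\le H_{qQ}^2\cdot\sL^{d-2}\le 2cq^2\mu+c^2M^2\cdot\sL^{d-2}.$$
Letting $q\to\infty$ shows that $\mu>0$.

\subsection{An auxiliary function}

We construct a function on the graph of a multiplication map, a device familiar from transcendence theory; see for example \cite{DH}. We first bound some Taylor coefficients.

Say that $f\in\sO(U)$ has degree at most $j$ if it extends to a section of $jM$ on the normalization of the projective closure of $U$. This is a condition at finitely many discrete valuations of $F$. A function regular along the zero section of $\sB$ has an expansion $\sum_\alpha f_\alpha u^\alpha$ in $\sO(U)[[u_1,u_2]]$. By the implicit function theorem, it converges near $0$ for each of these valuations. Hence $\deg f_\alpha=O(|\alpha|+1)$.

After enlarging $c$, the coefficients of each $u_j$ satisfy $\deg f_\alpha\le c|\alpha|$. The series $[p]^*u_1$ and $[p]^*u_2$ have no terms of degree below $2$, so we may also assume that their coefficients satisfy $\deg f_\alpha\le c(|\alpha|-1)$. The first bound is preserved by products, and by substitution of series satisfying the second. Therefore, for every power $n$ of $p$, all monomials in the $u_j$ and the $[n]^*u_j$ satisfy
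\begin{equation}\label{eq taylor}
\deg f_\alpha\le c|\alpha|.
\end{equation}
The constant $c$ is fixed from now on.

\begin{lem}\label{lem aux}
Let $\tau$ be a positive integer. There are a power $n$ of $p$, positive integers $m,D$, and a form $\Phi(x,y)$ of bidegree $(D,D)$ with the following properties.
\begin{itemize}
\item[(1)] The coefficients of $\Phi$ are sections of $DN$, where $N=H_{mP}+M$.
\item[(2)] The section $\Phi(x,[n]x)$ is not identically zero on $\sB$.
\item[(3)] It vanishes to order at least $\tau nD$ along the zero section.
\end{itemize}
\end{lem}

\begin{proof}
Choose $n$ so large that $t=\tau n$ satisfies $t^2(2+dct)<n^4$. As $m\to\infty$, we have
$$N^d\ge N^{d-1}\cdot M\sim\mu\, m^{2d-2},\qquad N^{d-j}\cdot M^j=O(m^{2d-4})\quad(j\ge2).$$
Since $\mu>0$, we can fix $m$ such that $(N+ctM)^d\le(2+dct)N^d$. Take a normal projective compactification of $U$ on which $N$ and $M$ are globally generated line bundles.

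On the generic fiber of $\sB$, forms of bidegree $(D,D)$ in $(x,[n]x)$ are sections of $\sO((n^2+1)D)$, and for large $D$ they give all of its sections. By Riemann--Roch on an abelian surface, we can select $n^4D^2$ monomials which are linearly independent over $F$. We look for $\Phi$ as a combination of them with coefficients in $H^0(DN)$. Every nontrivial combination satisfies (2).

Condition (3) asks for the vanishing of at most $t^2D^2$ Taylor coefficients. By \eqref{eq taylor}, each of them lies in $H^0(D(N+ctM))$, and depends $k$-linearly on $\Phi$. So a nontrivial solution exists if
$$n^4\,h^0(DN)>t^2\,h^0(D(N+ctM)).$$
Our choices give $n^4N^d>t^2(N+ctM)^d$. By asymptotic Riemann--Roch for nef line bundles, the displayed inequality holds for large $D$.
\end{proof}

\subsection{Proof of Proposition \ref{pro isolated}}

Fix $\tau$, and take $n,m,D,\Phi$ from Lemma \ref{lem aux}. For a power $q$ of $p$, set $\Phi_q=\Phi(qQ,nqQ)$. It is a section of $D(N+H_{qQ}+H_{nqQ})$. By \eqref{eq Jq}, its germ along $Z$ lies in $\fm^{\tau nDq}$.

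We claim that $\Phi_q\ne0$ for large $q$. Let $\phi(u_1,u_2)$ be the leading form of the expansion of $\Phi(x,[n]x)$, and let $j$ be its degree. In a local trivialization,
$$\Phi_q\equiv\phi(u_1(qQ),u_2(qQ))\pmod{J_q^{j+1}}.$$
The ring $\sO_{U,Z}$ is normal of dimension $2$, so the two generators of $J_q$ form a regular sequence. The graded ring of $J_q$ is therefore a polynomial ring over $\sO_{U,Z}/J_q$. If $\Phi_q=0$, then all coefficients of $\phi$ lie in $J_q\subset\fm^q$. This is impossible for large $q$, and the claim follows.

Let $\Psi_q$ be a general $k$-linear combination of $x_1(nqQ)$ and $x_2(nqQ)$. It is a section of $H_{nqQ}$ with germ in $\fm^{nq}$. As $J_{nq}$ is $\fm$-primary, $Z$ is an irreducible component of the common zero locus of $\Phi_q$ and $\Psi_q$. Apply Lemma \ref{lem bezout}, divide by $D$, and use \eqref{eq bounds} and \eqref{eq degenerate}. We get
\begin{align*}
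\tau n^2q^2w&\le(N+H_{qQ}+H_{nqQ})\cdot H_{nqQ}\cdot\sL^{d-2}\\
&\le\big((m^2+2n^2q^2)\sL+4cM\big)\cdot(n^2q^2\sL+cM)\cdot\sL^{d-2}\\
&=6cn^2q^2\mu+cm^2\mu+4c^2M^2\cdot\sL^{d-2}.
\end{align*}
Letting $q\to\infty$ gives $\tau w\le6c\mu$. But $w>0$, and $w,c,\mu$ do not depend on $\tau$. This contradiction proves the proposition. \qed

\section{Dimension of torsion loci}\label{sec ax}

Here we produce the zeros to which Proposition \ref{pro isolated} will be applied. No restriction on the simple factors is needed in this section.

\begin{pro}\label{pro torsion}
Let $U\to T$ be a smooth morphism of smooth varieties over a finite field, with geometrically connected fibers of dimension $d$. Let $k$ be an algebraic closure of the function field of $T$, and let $F$ be the function field of $U\times_T k$. Let $P$ be a section of an ordinary abelian scheme $\sA\to U$ which generates $\sA_F$, and let $\gamma$ be its expected rank for $F/k$.

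Then there are an integer $a\ge1$ and a point $s\in U(\overline\F_p)$ with $aP(s)=0$ such that, in the fiber of $U\to T$ through $s$, the zero locus of $aP$ has dimension at most $d-\gamma$ at $s$.
\end{pro}

\subsection{An inequality of Ax--Schanuel type}

Let $k$ be any algebraically closed field of characteristic $p$, and let $E$ be the separable closure of a finitely generated extension of $k$. The group
$$\widehat E=\varprojlim E^\times/(E^\times)^{p^n}$$
is a torsion-free and $p$-adically separated $\Z_p$-module. We write it additively.

Let $\Lambda\subset\widehat E$ be a finitely generated submodule. Let $K_n$ be the field generated over $E^{p^n}$ by representatives of the image of $\Lambda$ in $E^\times/(E^\times)^{p^n}$. Define $\delta_n(\Lambda)$ by
$$[K_n:E^{p^n}]=p^{\delta_n(\Lambda)}.$$
The next proof adapts the argument of Ax \cite{Ax}. Other versions of his theorem in positive characteristic were given by Kowalski \cite{Kow}.

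\begin{lem}\label{lem ax}
The sequence $\delta_n(\Lambda)/n$ is non-decreasing and converges to an integer $\rho(\Lambda)$. There is an algebraically closed field $k'$ between $k$ and $\overline E$ such that
$$\rho(\Lambda)\ge\trdeg(k'/k)+\rank\Lambda',$$
where $\Lambda'$ is the image of $\Lambda$ in $\widehat{Ek'}$.
\end{lem}

\begin{proof}
We have $K_{n+1}\subset K_n$ and $K_n^pE^{p^n}=K_{n-1}^p$. So the space of differentials $\Omega_n=\Omega_{K_n/E^{p^n}}$ has dimension $\delta_n-\delta_{n-1}$. Logarithmic differentiation defines a surjection $(\Lambda/p\Lambda)\otimes K_n\to\Omega_n$. Denote its kernel by $R_n$.

The natural maps $\Omega_{n+1}\to\Omega_n$ show that the subspaces $R_n\otimes_{K_n}E$ of $(\Lambda/p\Lambda)\otimes E$ decrease. Let $R$ be their eventual value. Then $\delta_n-\delta_{n-1}$ is non-decreasing, with eventual value
$$\rho(\Lambda)=\rank\Lambda-\dim R.$$
As $\delta_0=0$, the first assertion follows. Moreover, the reduced echelon basis of $R$ has its entries in every $K_n$. So $R$ is defined over $K_\infty=\bigcap_nK_n$.

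We prove the second assertion by induction on $\trdeg(E/k)$. The saturation of $\Lambda$ in $\widehat E$ contains no $\Q_p$-line, so it is finitely generated. Passing to it changes $\delta_n$ by a bounded amount. We may thus assume that $\Lambda$ is saturated.

Suppose first that $K_\infty=k$. We show that $R=0$, so that $k'=k$ works. Take $n$ large, and let $f_i\in K_n$ represent a basis of $\Lambda$. Let $(c_i)$ be a $k$-rational vector of $R$. Then $\sum_ic_i\,\partial f_i/f_i=0$ for every derivation $\partial$ of $K_n/E^{p^n}$. Apply this to both $\partial$ and $\partial^p$, and use the identity
$$\partial^pf/f=(\partial f/f)^p+\partial^{p-1}(\partial f/f).$$
It gives $\sum_ic_i(\partial f_i/f_i)^p=0$, so $(c_i^{1/p})\in R$. Hence $R$ is defined over $\F_p$. If $R\ne0$, then some $\lambda\in\Lambda\setminus p\Lambda$ has a representative $f$ with $df=0$ in $\Omega_n$. This forces $f\in K_{n-1}^p\subset E^p$. So $\lambda\in p\widehat E$, contrary to saturation.

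Suppose now that $K_\infty\ne k$. As $\bigcap_nE^{p^n}=k$, there are $y\in E\setminus E^p$ and $j\ge0$ with $y^{p^j}\in K_\infty$. Put $k_1=\overline{k(y)}$ and $E_1=Ek_1$, and let $\Lambda_1$ be the image of $\Lambda$ in $\widehat{E_1}$. Since $E_1^{p^n}$ contains $E^{p^n}(y)$, we have
$$p^{j+\delta_n(\Lambda)}\ge[K_n(y):E^{p^n}]=p^n\,[K_n(y):E^{p^n}(y)]\ge p^{n+\delta_n(\Lambda_1)}.$$
Thus $\rho(\Lambda)\ge1+\rho(\Lambda_1)$. We conclude by the induction hypothesis for $E_1/k_1$.
\end{proof}

\subsection{Kummer classes}

Let $A$ be an ordinary abelian variety of dimension $g$ over a separably closed field $E$. A \emph{lift} of $P\in A(E)$ is a sequence $\widetilde P=(P_n)_{n\ge0}$ with
$$P_n\in A^{(p^n)}(E),\qquad P_0=P,\qquad \Ver(P_{n+1})=P_n.$$
Lifts exist because $\Ver$ is \'etale. The lifts of $0$ form the \'etale Tate module $\T\simeq\Z_p^g$. Let $\X\simeq\Z_p^g$ be the character module of the connected part of $A[p^\infty]$. It is the \'etale Tate module of the dual abelian variety.

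The fiber $(\Fr^n)^{-1}(P_n)$ is a torsor under $\ker\Fr^n$. Pushing it out along $\chi\in\X$ gives a class in $H^1(E,\mu_{p^n})=E^\times/(E^\times)^{p^n}$. Multiplication by $p$ maps the torsor of level $n+1$ to that of level $n$. So these classes define an element
$$\langle\widetilde P,\chi\rangle\in\widehat E.$$
The pairing is bi-additive, and functorial in $A$ and $E$. On $\T\times\X$ it is the Serre--Tate pairing, that is, the class of the connected--\'etale sequence of $A[p^\infty]$. Put $\Lambda(\widetilde P)=\langle\widetilde P,\X\rangle$.

We bound the rank of this module from below, first without any extension of constants. The following statement records the outside results that we use. A similar use of them appears in Ambrosi's work \cite{Amb} on perfect points.

\begin{thm}[de Jong, D'Addezio]\label{thm tate}
Let $A$ be an ordinary abelian variety over a field $F_0$ finitely generated over $\F_p$.
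\begin{itemize}
\item[(1)] We have $\End(A)\otimes\Z_p=\End(A[p^\infty])$.
\item[(2)] Every Galois-stable subspace of $\T_\Q$ or of $\X_\Q$ is the image of an idempotent of $\End(A)\otimes\Q_p$.
\end{itemize}
\end{thm}

\begin{proof}
Part (1) is \cite[Theorem 2.6]{dJ98}. For (2), it suffices by duality to treat $\T_\Q$. Spread $A$ out to an ordinary abelian scheme over a smooth variety over a finite field. Its first crystalline cohomology $\sM$ is an overconvergent $F$-isocrystal \cite{Ete}, and is semisimple as such; see \cite{Pal} and \cite[\S5.1]{DA}.

The annihilator of a stable subspace $W\subset\T_\Q$ corresponds to a subobject $\sN$ of the unit-root part of $\sM$. The theorem on $\dagger$-hulls \cite[\S1.2]{DA} applies to any convergent subobject of an overconvergent $F$-isocrystal with constant slopes. It says that this subobject and the smallest overconvergent subobject containing it have the same part of minimal slope. So $\sN$ is the unit-root part of a direct summand of $\sM$.

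By full faithfulness of the Dieudonn\'e functor \cite{dJ95} and by (1), a projector onto this summand comes from an idempotent $e\in\End(A)\otimes\Q_p$. Then $W=(1-e)\T_\Q$.
\end{proof}

\begin{lem}\label{lem absolute}
Let $A/F_0$ be as in Theorem \ref{thm tate}, and let $E=F_0^\sep$. For every $P\in A(F_0)$ and every lift $\widetilde P$, the rank of $\Lambda(\widetilde P)\subset\widehat E$ is at least the dimension of the Zariski closure of $\Z P$.
\end{lem}

\begin{proof}
Let $G$ be the Galois group of $E/F_0$. Let $\M$ be the $p$-adic completion of the group of lifts of points of $A(F_0)$. As $A(F_0)$ is finitely generated, there is an exact sequence
$$0\longrightarrow\T\longrightarrow\M\longrightarrow A(F_0)\otimes\Z_p\longrightarrow0.$$
The pairing extends $G$-equivariantly to $\M\times\X$, and $\langle e\xi,\chi\rangle=\langle\xi,e^*\chi\rangle$ for $e\in\End(A)\otimes\Z_p$. We start with two observations.

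(i) If $\xi\in\M^G$ and $\langle\xi,\X\rangle=0$, then $\xi$ maps to $0$ in $A(F_0)\otimes\Z_p$. To see this, fix $n$ and approximate $\xi$ by a lift $(Q_j)$ of a point $Q\in A(F_0)$. If the approximation is close enough, then $Q_n$ is $G$-invariant and its torsor is trivial. So $Q_n=\Fr^n(R)$ with $R\in A(E)$. As Frobenius is injective on points, $R$ is $G$-invariant. Hence $Q\in p^nA(F_0)$, and the image of $\xi$ is divisible by $p^n$ for all $n$.

(ii) Let $\T_0\subset\T_\Q$ be the subspace pairing trivially with $\X$. Then $\T_0=e_0\T_\Q$ for an idempotent $e_0\in\End(A)\otimes\Q_p$ with $e_0^*\X=0$. Indeed, Theorem \ref{thm tate}(2) gives an idempotent $e_1$ with $\T_0=e_1\T_\Q$. The connected--\'etale sequence of $e_1A[p^\infty]$ splits over $E$. The splitting is unique, so it is defined over $F_0$. By Theorem \ref{thm tate}(1), we can take $e_0$ to be the projector onto the \'etale summand.

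Let $\Lambda_0\subset\widehat E_\Q$ be the $\Q_p$-span of $\langle\T,\X\rangle$, and set
$$W=\{\chi\in\X_\Q:\ \langle\widetilde P,\chi\rangle\in\Lambda_0\}.$$
This space does not depend on the lift, so it is $G$-stable. Write $W=e^*\X_\Q$ by Theorem \ref{thm tate}(2).

Choose a Frobenius element $\sigma\in G$ at a closed point of an ordinary model, with residue field $\F_q$. Its eigenvalues on $\T$ and on $\X$ are algebraic numbers of complex absolute value $q^{1/2}$. In particular, $\sigma$ fixes some $\xi\in\widetilde P+\T_\Q$. The map $\langle\xi,\cdot\rangle:W\to\Lambda_0$ commutes with $\sigma$. The eigenvalues on $\Lambda_0$ have absolute value $q$, so this map is zero. In other words, $\langle e\xi,\X\rangle=0$.

All Galois conjugates of $e\xi$ also pair trivially with $\X$, so they differ from $e\xi$ by elements of $\T_0$. Put $e'=(1-e_0)e$. Then $e'\xi$ is $G$-invariant and pairs trivially with $\X$. By (i), $e'P=0$ in $A(F_0)\otimes\Q_p$.

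Hence $e'$ is a $\Q_p$-linear combination of endomorphisms killing $P$. These vanish on the identity component $A_P$ of the closure of $\Z P$. By (ii), we have $W=e'^*\X_\Q$, so the characters in $W$ are trivial on $A_P$. It follows that $\dim W\le g-\dim A_P$. As $W$ contains the kernel of $\langle\widetilde P,\cdot\rangle$, the lemma follows.
\end{proof}

\subsection{Extension of constants}

We now pass to the field $k'$ supplied by Lemma \ref{lem ax}. The $\ell$-adic part of the next proof is Kummer theory in the style of Ribet \cite{Rib}.

\begin{lem}\label{lem relative}
Let $A/F_0$ be as in Theorem \ref{thm tate}, and let $P\in A(F_0)$ generate $A$. Let $k'\subset\overline{F_0}$ be algebraically closed, and put $E'=F_0^\sep k'$. There is an abelian subvariety $B$ of $A_{\overline{F_0}}$ such that $(A/B,P)$ descends to $k'$ and, for every lift $\widetilde P$, the module $\Lambda(\widetilde P)\subset\widehat{E'}$ has rank at least $\dim B$.
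\end{lem}

\begin{proof}
Replace $F_0$ by its compositum with a suitable finitely generated subfield of $k'$. We may then assume that $F_0$ is a regular extension of a field $k_0$ with $\overline{k_0}=k'$. Spread $F_0/k_0$ out to a smooth morphism $U\to T$ of smooth varieties over a finite field, with geometrically connected fibers. Spread $A$ out to an ordinary abelian scheme over $U$ with section $P$.

Let $G$ and $H$ be the absolute Galois groups of $F_0$ and $F_0k'$, so that $H$ is normal in $G$. Fix a prime $\ell\ne p$ and put $V=V_\ell A$. The point $P$ defines a Kummer extension
$$0\longrightarrow V\longrightarrow V_P\longrightarrow\Q_\ell\longrightarrow0.$$
Let $\mathfrak b\subset\End_H(V)$ be the left ideal of those maps which extend $H$-equivariantly to $V_P$. Let $W\subset V$ be their common kernel. It is $G$-stable.

By the theorem of Zarhin and Mori \cite{Zar}, $V$ is a semisimple $G$-module with commutant $\End(A)\otimes\Q_\ell$. So $W=\ker e$ for some $e\in\End(A)\otimes\Q_\ell$. Moreover, $V$ is semisimple over $H$. Thus $\mathfrak b$ is generated by an idempotent, and contains every $H$-endomorphism killing $W$. In particular $e\in\mathfrak b$, which means that $eP$ has trivial class in $H^1(H,V)$.

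Let $\Gamma\subset A(F_0k')$ be the image of the group of $k'$-points of the $F_0k'/k'$-trace. It is divisible, and $A(F_0k')/\Gamma$ is finitely generated by the Lang--N\'eron theorem \cite{Con}. So $(A(F_0k')/\Gamma)\otimes\Q_\ell$ injects into $H^1(H,V)$. It follows that $e\in\mathfrak a\otimes\Q_\ell$, where
$$\mathfrak a=\{\phi\in\End(A):\ \phi P\in\Gamma\}.$$
Let $B$ be the largest abelian subvariety of $A_{\overline{F_0}}$ killed by $\mathfrak a$. Then $V_\ell B\subset W$. Since $P$ generates $A$, every $\phi\in\mathfrak a$ maps $A$ into the image of the trace. Generators of $\mathfrak a$ therefore give a homomorphism with finite kernel from $A/B$ to a power of the trace, sending $P$ to a $k'$-point. Thus $(A/B,P)$ descends to $k'$.

By the specialization theorem \cite[Theorem 8.18.2]{Kat}, the geometric monodromy group of a lisse $\ell$-adic sheaf on the fibers of $U\to T$ is constant over a dense open subset of $T$. Apply it to $V_P$, and choose a closed point $t$ in this subset. Let $(A_t,P_t)$ be the pair over the function field of $U_t$, and let $r$ be the dimension of the closure of $\Z P_t$. Some endomorphism of $A_t$ kills $P_t$ and has kernel of dimension $r$. It defines an element of $\mathfrak b$. Hence
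$$2\dim B\le\dim W\le2r.$$

Finally, $\widetilde P$ and $\X$ are defined over a pro-finite \'etale cover of $U$, so $\widetilde P$ specializes to a lift $\widetilde P_t$ of $P_t$. Locally on this cover, the class of $\langle\widetilde P,\chi\rangle$ modulo $p^n$ is represented by a unit $f$. If $f$ is a $p^n$-th power in $E'$, then its Hasse derivatives over $T$ of orders $1,\dots,p^n-1$ vanish identically. So $f$ is also a $p^n$-th power on the fiber over $t$. Therefore the rank of $\Lambda(\widetilde P)$ in $\widehat{E'}$ is at least that of $\Lambda(\widetilde P_t)$. The latter is at least $r$ by Lemma \ref{lem absolute}.
\end{proof}

\subsection{Proof of Proposition \ref{pro torsion}}

We first control the $p$-part of the torsion values. For a closed point $s\in U$ with Frobenius $\sigma_s$, the $p$-primary part of the group of rational points of $\sA_s$ has order $|\det(1-\sigma_s\,|\,\T)|_p^{-1}$. Fix one value $p^j$ of this number. It is taken on a nonempty open union of conjugacy classes of $\pi_1(U)$. By Chebotarev's theorem, it is taken at a Zariski dense set of closed points. After replacing $P$ by $p^jP$, we may therefore assume that $P(s)$ has order prime to $p$ for a dense set of $s$.

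Put $E=F^\sep$. By Lemmas \ref{lem ax} and \ref{lem relative}, every lift satisfies $\rho(\Lambda(\widetilde P))\ge\gamma$. So the sets of lifts defined by
\begin{equation}\label{eq delta}
\delta_n(\Lambda(\widetilde P))>n(\gamma-1)
\end{equation}
increase with $n$ and cover the compact space of all lifts. They are open, as $\delta_n$ depends only on $P_n$. Fix $n$ such that \eqref{eq delta} holds for all lifts, and put $q=p^n$.

Let $U_n\to U$ be the finite \'etale cover parametrizing a point $P_n$ with $\Ver^n(P_n)=P$ and an isomorphism $\ker\Fr^n\simeq\mu_q^g$. Locally on $U_n$, the torsor $(\Fr^n)^{-1}(P_n)$ is given by units $f_1,\dots,f_g$. For a geometric point $x$ of $U_n$, let $(\sO_x,\fm_x)$ be the local ring of the geometric fiber over $T$, and set
$$\lambda(x)=\operatorname{length}\ \sO_x\big/\big(\fm_x^{[q]},\,f_1-f_1(x),\dots,f_g-f_g(x)\big).$$
This is the fiber dimension of the coherent sheaf $\sO_{U_n}\otimes_{\mathcal R}\sO_{U_n}$, where $\mathcal R$ is the subring generated by $\sO_T$, the $q$-th powers and the $f_i$. At a generic point of $U_n$, its value is
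$$[E:E^q(f_1,\dots,f_g)]=p^{nd-\delta_n}<q^{d-\gamma+1}.$$
Hence $\lambda<q^{d-\gamma+1}$ above a dense open subset of $U$. Choose $s$ in this subset such that the order $a$ of $P(s)$ is prime to $p$.

Let $Z$ be an irreducible component through $s$ of the zero locus of $aP$ in the fiber. Choose $a'$ with $a'q\equiv1\pmod a$. Over $Z$, the section $\Fr^n(a'P)$ is a preimage of $P$ under $\Ver^n$. Take $x\in U_n$ above $s$ with $P_n(x)=\Fr^n(a'P(s))$. Since $\Ver^n$ is \'etale, $P_n=\Fr^n(a'P)$ on the preimage of $Z$ near $x$. So the torsor is trivial there, and the $f_i$ restrict to $q$-th powers. This gives
$$\lambda(x)\ge\operatorname{length}\ \sO_{Z,s}/\fm_s^{[q]}\ge q^{\dim Z}.$$
The second inequality holds because the middle term is the number of generators of $\sO_{Z,s}$ over its subring of $q$-th powers, while the last term is its rank. We conclude that $\dim Z\le d-\gamma$. \qed

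\section{Proof of the main theorems}\label{sec final}

We begin with Theorem \ref{thm rank}. In view of Lemma \ref{lem upper}, it remains to show that $\nu(P)\ge\gamma(P)$.

\subsection{Reductions}

After an isogeny and a finite extension of $F$, we have $A=A_0\times A_1$ and $P=(Q_0,Q_1)$. Here $A_0$ is defined over $k$, and $A_1$ is a product of ordinary abelian varieties of dimension at most $2$. We use that supersingular elliptic curves are defined over $k$.

Let $k_1$ be the algebraic closure of $k(Q_0)$ in $\overline F$, and put $r=\trdeg(k_1/k)$. Let $\nu_1$ and $\gamma_1$ be the rank and the expected rank of $Q_1$ for $Fk_1/k_1$. If $(A_1/B,Q_1)$ descends to a field $k'\supset k_1$, then so does $(A/B,P)$. Hence $\gamma(P)\le r+\gamma_1$.

On the other hand, $Fk_1$ is the function field of a component $Y$ of the geometric generic fiber of $U$ over $Q_0(U)\subset A_0$. In $U_{k_1}$, it is a component of codimension $r$ of the zero locus of $r$ sections of $H_{Q_0}=\sL_{Q_0}$. By Lemma \ref{lem bezout},
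$$\sL_{Q_0}^r\cdot\sL_{Q_1}^{\nu_1}\cdot M^{d-r-\nu_1}\ge\sL_{Q_1}^{\nu_1}\cdot M^{d-r-\nu_1}\cdot Y>0.$$
So $\nu(P)\ge r+\nu_1$. Replacing $k$ by $k_1$ and $P$ by $Q_1$, we reduce to the following case.
\begin{itemize}
\item[(a)] $A$ is a product of ordinary abelian varieties of dimension at most $2$.
\end{itemize}

All the data come by base change from an algebraically closed subfield of $k$ of finite transcendence degree over $\F_p$. Passing to this subfield leaves the intersection numbers unchanged and cannot decrease the expected rank. So we may add a second condition.
\begin{itemize}
\item[(b)] $k$ has finite transcendence degree over $\F_p$.
\end{itemize}

\subsection{The rank formula}

By (a) and (b), a model of $(A,P)$ spreads out to the situation of Proposition \ref{pro torsion}, with $\sA\to U$ a fibered product of ordinary abelian schemes of relative dimension at most $2$. We spread out the affine and projective embeddings as well. Put $\gamma=\gamma(P)$. Let $a$ and $s$ be given by the proposition, and let $U_t$ be the fiber through $s$.

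Cut $U_t$ by $d-\gamma$ general hyperplanes through $s$, and let $Y$ be a component of the intersection containing $s$. Then $\dim Y=\gamma$, and $s$ is an isolated zero of $aP|_Y$. Proposition \ref{pro isolated} and Lemma \ref{lem bezout} give
\begin{equation}\label{eq special}
\sL_P^\gamma\cdot M^{d-\gamma}\cdot U_t\ge\sL_P^\gamma\cdot Y>0.
\end{equation}

It remains to return to the generic fiber. For each $n$, the number $H_{nP}^\gamma\cdot M^{d-\gamma}\cdot U_t$ is the length of a finite subscheme of $U_t$ cut out by $d$ general hyperplanes over $\overline\F_p$. The same equations define a subscheme of $U_{\overline\F_p}$ which is quasi-finite and flat over $T_{\overline\F_p}$ at these points. So the isolated points of its geometric generic fiber have at least the same total length. By Lemma \ref{lem bezout}, the corresponding intersection number on the geometric generic fiber is at least that on $U_t$.

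Divide by $n^{2\gamma}$ and let $n\to\infty$. By \eqref{eq special}, we obtain $\nu(P)\ge\gamma$. Theorem \ref{thm rank} is proved. \qed

\subsection{Small points}

We now prove Theorem \ref{thm bog}. Among the pairs $(B,k')$ in \eqref{eq gamma} with $B\ne A_{\overline F}$, choose one minimizing $\dim B+d'$, where $d'=\trdeg(k'/k)$. The pair $(0,\overline F)$ shows that
\begin{equation}\label{eq minimal}
\dim B+d'\le\dim X+1\le g.
\end{equation}
As $X$ has no constant quotient, $k'$ contains $K$.

Let $(A',P')$ be a descent of $(A/B,P)$ to $k'$. It is defined over a finitely generated field $F'\supset K$ with algebraic closure $k'$. The variety $A'$ has small factors and is generated by $P'$.

We claim that $\gamma(P')=d'$. Suppose that $(A'/B',P')$ descends to $k''$. If $B'\ne A'$, then $\dim B'+\trdeg(k''/k)\ge d'$ by minimality. If $B'=A'$, then $\dim B'=g-\dim B\ge d'$ by \eqref{eq minimal}. This proves the claim. By Theorem \ref{thm rank}, we have $\nu(P')=d'$.

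Let $C_0$ be the smooth projective curve with function field $K$. Enlarge $F$ so that it contains $F'$ and the map $A\to A'_F$ is defined over it. Choose models with dominant morphisms $U\to U'\to C_0$. Lemma \ref{lem big}, applied on $U'$, gives $\epsilon'>0$ such that
$$\sL_{P'}(C)\ge\epsilon'\deg(C/C_0)$$
for all curves $C$ in a dense open subset of $U'$. On $U$, the pull-back of $\sL_{P'}$ is bounded by a multiple of $\sL_P$. So there is $\epsilon>0$ with $\sL_P(C)\ge\epsilon\deg(C/C_0)$ for all curves in a dense open subset of $U$.

Every $\overline K$-point $x$ of a suitable dense open subset of $X$ lifts to such a curve $C$ dominating $C_0$. Up to a fixed positive factor depending on the polarization, $\hat h(x)$ equals $\sL_P(C)/\deg(C/C_0)$. Thus $\hat h$ has a positive lower bound on this open subset of $X$, and Theorem \ref{thm bog} follows. \qed

\end{document}
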